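\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\O}{\Omega}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
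\newtheorem{fact}[theorem]{Fact}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Non-cubulated strictly convex projective manifolds]{Closed strictly convex projective manifolds\\ that are not cubulated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq7$ we construct a closed strictly convex projective manifold whose fundamental group is not cubulated. This answers a question of Agol. The group contains a complex hyperbolic lattice, and for $n\geq13$ there are also examples containing an infinite Kazhdan group.
\end{abstract}

\maketitle

\section{Introduction}

Closed strictly convex projective manifolds are close relatives of closed real hyperbolic manifolds. By work of Benoist \cite{Be1}, their fundamental groups are Gromov-hyperbolic and their geodesic flows are Anosov. An account of the subject can be found in \cite{BeS}. We are interested here in whether the resemblance extends to actions on cube complexes.

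\medskip

A domain $\O\subset\R\mathbb{P}^n$ is \emph{properly convex} if it is bounded and convex in an affine chart, and \emph{strictly convex} if in addition $\partial\O$ contains no segment. When a discrete group $\G$ of projective transformations acts freely on such a domain, we call $\O/\G$ a \emph{convex} (resp.\ \emph{strictly convex}) \emph{projective manifold}. If the quotient is compact, $\G$ is said to \emph{divide} $\O$. A group is \emph{cubulated} if it acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. The problem list \cite{DHM} opens with the following:

\begin{question}[Agol {\cite[Problem 1.1]{DHM}}]\label{q:agol}
Is the fundamental group of every closed strictly convex projective manifold cubulated?
\end{question}

We show that the answer is negative.

\begin{theointro}\label{thm:main}
Let $H=\mathrm{SU}(2,1)$ and $n\geq7$, or let $H=\mathrm{Sp}(2,1)$ and $n\geq13$. Then there is a closed convex projective $n$-manifold $X=\O/\G$ with the following properties:
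\begin{enumerate}
\item\label{it:strict} The domain $\O$ is strictly convex, so $\G$ is Gromov-hyperbolic.
\item\label{it:sub} The group $\G$ has a quasiconvex subgroup isomorphic to a cocompact lattice of $H$.
\item\label{it:cub} The group $\G$ is not cubulated. None of its finite-index subgroups embeds in a Coxeter group or in a right-angled Artin group.
\item\label{it:T} If $H=\mathrm{Sp}(2,1)$, then $\G$ does not have the Haagerup property.
\end{enumerate}
\end{theointro}

\subsection*{Cubulations and divisible convex domains}

Question \ref{q:agol} has a positive answer for $n\leq3$, by geometrisation and \cite{BW}. In higher dimension, the classical strictly convex examples also point towards a positive answer. Bending \cite{JM} does not change the fundamental group, and the arithmetic hyperbolic manifolds of simplest type are cubulated \cite{BHW}. So are the hyperbolic Coxeter groups \cite{NR}, such as the one in \cite{Be3}. Kapovich's examples \cite{Ka} are Gromov--Thurston manifolds, which can be cut along hypersurfaces into convex arithmetic pieces. This is the setting of Wise's hierarchy theorem \cite{Wi} (see also \cite{Gi}).

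\medskip

Without strict convexity the question would be empty, since cocompact lattices of $\mathrm{SL}_3\R$ divide a convex domain. The obvious hyperbolic candidates for a counterexample are the complex and quaternionic hyperbolic lattices. They act convex cocompactly on projective spaces \cite{DGK,Zi}, but Riolo, Seppi and Slavich \cite{RSS} showed that they never divide a convex domain. Theorem \ref{thm:main} says that they can nevertheless sit inside a group dividing a strictly convex one.

\medskip

Our bounds $7$ and $13$ come from the dimensions of the representations of $H$ that we use. We do not settle the dimensions $4$, $5$ and $6$. Nor does the method say anything about real hyperbolic manifolds, a special case that Agol singles out in \cite{DHM}.

\subsection*{On the proof}

We start from a compact convex projective manifold with boundary whose fundamental group is a lattice $\Lambda<H$, and we close it up with pieces of arithmetic real hyperbolic manifolds. The quadratic forms of two adjacent pieces differ by a multiple of the square of a linear form. This is at once a projective bending \cite{JM} and a hybrid in the sense of Gromov and Piatetski-Shapiro \cite{GPS}. Kapovich \cite{Ka} and Blayac and Viaggi \cite{BV} glue arithmetic pieces with corners of codimension two, using dihedral symmetry. We have to deal with corners of all codimensions and with no symmetry.

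\medskip

We first surround the convex core of $\Lambda$ by a piecewise quadric hypersurface. By inclusion--exclusion, we then add finitely many orbits of small piecewise quadric bodies so that every local picture occurs with constant multiplicity at infinity. These multiplicities solve a system of gluing equations. We realise the solution one dimension at a time, passing to a finite cover before each step. The use of gluing equations together with finite covers goes back to Agol \cite{Ag}, and the idea of adding extra sheets to make a gluing possible is reminiscent of Calegari's work on immersed surfaces \cite{Ca}. The covers that we need come from the virtual retractions of Bergeron, Haglund and Wise \cite{BHW}. Finally, convexity follows from a criterion of Koszul, and strict convexity from a limiting argument.

\subsection*{Structure of the paper}

Section \ref{sec:prelim} collects the results that we quote and describes the lattice $\Lambda$. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}.

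\section{Preliminaries}\label{sec:prelim}

We work in the sphere of rays $\Sb^n$ of a real vector space $V$ of dimension $n+1$, and projective structures have their transition maps in $\mathrm{SL}^\pm(V)$. The space $V$ will be defined over $k=\Q(\sqrt2)$, whose non-trivial automorphism is denoted by $\sigma$. We write $t_+=\max(t,0)$.

\subsection{Two convexity criteria}

A positively homogeneous function of degree one on an open cone of $V$ is \emph{strongly concave} if it is $C^{1,1}$ and its Hessian is, almost everywhere and locally uniformly, negative definite on a complement of the radial direction. This notion makes sense on a projective manifold, by using the cones over the charts.

\begin{fact}[Koszul \cite{Ko}, see also \cite{CLT}]\label{fact:koszul}
If a closed connected projective manifold carries a positive strongly concave function, then its developing map is a diffeomorphism onto a properly convex domain.
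\end{fact}

This is usually stated for smooth functions. To reduce to that case, mollify in charts and use a partition of unity. The resulting error in the Hessian is controlled by $C^1$-distances, which tend to zero.

\begin{fact}[Benoist \cite{Be1,Be2}]\label{fact:benoist}
Let $\G$ divide $\O$. Then $\G$ is Gromov-hyperbolic if and only if $\O$ is strictly convex. If $\O$ is not strictly convex, then its intersection with some projective plane is an open triangle.
\end{fact}

\subsection{Arithmetic ellipsoids}

By an \emph{ellipsoid} $E$ of dimension $d\geq0$ we mean the following data: a subspace $V_E\subset V$ and a quadratic form $q_E$ on it, both defined over $k$, such that $q_E$ has signature $(d,1)$ and $q_E^\sigma$ is positive definite, together with a component of $\{q_E<0\}\subset\Sb^n$. We denote this component by $E$ too, and give it its hyperbolic metric.

A \emph{section} $\tau$ of $E$ is an ellipsoid obtained by restricting to a subspace. We extend the isometries of $\tau$ to $E$ by the identity on the orthogonal complement of $V_\tau$.

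The form $q_E$ is anisotropic over $k$, so disjoint sections have no ideal point in common. Hence, for two sections $\tau,\tau'$ of $E$:
\begin{itemize}
\item[$(*)$] for each $\rho$, the set of points within distance $\rho$ of both $\tau$ and $\tau'$ lies at bounded distance from $\tau\cap\tau'$ if $\tau\cap\tau'\neq\varnothing$, and is bounded otherwise.
\end{itemize}

The arithmetic subgroups of $\mathrm{O}(q_E,k)$ that preserve $E$ act cocompactly on it.

\begin{fact}[Bergeron--Haglund--Wise \cite{BHW}]\label{fact:BHW}
Such an arithmetic group has a torsion-free finite-index subgroup in which every quasiconvex subgroup is a retract of a finite-index subgroup, and is therefore separable.
\end{fact}

This property passes to finite-index subgroups, and is trivial for $d\leq1$.

\subsection{The lattice $\Lambda$}\label{sec:lattice}

Let $\Fb$ be $\Cb$ or the quaternions $\Hb$, and realise $H$ as the special unitary group of the Hermitian form $h(v,v)=|v_1|^2+|v_2|^2-\sqrt2\,|v_3|^2$ on $\Fb^3$. Since $h^\sigma$ is definite, any torsion-free arithmetic subgroup $\Lambda<H(k)$ is a cocompact lattice of $H$. We fix one.

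Let $V_0$ be the space of $h$-self-adjoint matrices with zero real trace. Its dimension is $8$ for $\Cb$ and $14$ for $\Hb$. We set
$$V=V_0\oplus\R^{n+1-\dim V_0},\qquad f(B,z)=-\sqrt2\,\mathrm{Re}\,\mathrm{tr}(B^2)+|z|^2,$$
with the obvious $k$-structure. The group $H$ acts by conjugation on $V_0$ and trivially on the second summand. Thus $\Lambda$ acts faithfully by $k$-rational maps preserving $f$, and $f^\sigma$ is positive definite.

Let $\Cc\subset V_0$ be the properly convex open cone of those $B$ with $h(Bv,v)>0$ for every null vector $v\neq0$. By Finsler's lemma, $B\in\Cc$ if and only if $h(Bv,v)+t\,h(v,v)$ is positive definite for some $t\in\R$. Equivalently, $B$ is diagonal in an $h$-orthogonal basis whose third vector is negative, with real eigenvalues $a_1,a_2>a_3$.

Every properly convex open cone of dimension $N$ has a canonical positive, smooth, strongly concave function that tends to $0$ at the boundary: the power $-1/N$ of its characteristic function \cite{Vi}. Let $u_\Cc$ be this function for $\Cc$. Let $\O_0\subset\Sb^n$ be the properly convex domain defined by $B\in\Cc$ and $|z|<u_\Cc(B)$, and let $u_0$ be the canonical function of the cone over $\O_0$. The group $\Lambda$ preserves $u_0$ and acts freely and properly on $\O_0$.

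\emph{Unless otherwise stated, a point $y\in\O_0$ is represented by the vector with $u_0(y)=1$.} The linear form $\varphi_y=d_yu_0$ is positive on $\overline{\O_0}$. The Hessian of $-\log u_0$ at $y$ gives a Euclidean norm $\|\cdot\|_y$ on $V$, and hence an invariant Riemannian metric on $\O_0$.

On the cone over $\O_0$, define
$$W(B,z)=\Big(|z|^4+\int_{h(v,v)=1}\big(-h(Bv,v)\big)_+^4\,dv\Big)^{1/4},$$
where $dv$ is an $H$-invariant smooth measure. By the description of $\Cc$, the integrand has compact support, locally uniformly in $B$. So $W$ is invariant, convex, homogeneous of degree one, and $C^3$ where it is positive.

The zero set of $W$ in $\O_0$ is given by $z=0$ and $a_1,a_2\geq0$. It is compact modulo $\Lambda$, and $f<0$ on it. The sets
$$C_t=\{y\in\O_0\mid W(y)\leq t\,u_0(y)\}$$
are convex, hence connected, so for small $t$ they lie in any prescribed cocompact neighbourhood of this zero set. We fix $\eps>0$ such that $C_{2\eps}/\Lambda$ is compact and $f<0$ on $C_{2\eps}$. The frontier $S$ of $C_\eps$ in $\O_0$ is a $C^3$ hypersurface with definite second fundamental form. We also fix $0<s<\eps/2$ such that $C_{\eps+2s}\smallsetminus C_\eps$ lies in a thin tubular neighbourhood of $S$, and we let $U$ be the interior of $C_{\eps+2s}$.

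\begin{lemma}\label{lem:limitset}
The set $U$ accumulates in $\partial\O_0$ only on a compact submanifold $L\subset\Sb^n$ of codimension at least two that contains no segment.
\end{lemma}

\begin{proof}
Let $L$ be the set of rays through the points $(vv^*,0)$, where $v\neq0$ is null and $*$ is the $h$-adjoint. It is a sphere of dimension $3$ or $7$. By the Cartan decomposition, a divergent sequence in $H$ subconverges, after rescaling, to a map $(B,z)\mapsto (h(Bw,w)\,vv^*,0)$ with $v,w$ null. As $h(Bw,w)>0$ on $\O_0$, the orbit of any compact set accumulates only on $L$. Finally, $f$ vanishes on $L$ and is negative on the open segment between two distinct points of $L$.
\end{proof}

\subsection{Piecewise quadrics}

In what follows, all the linear forms $\ell_j$ are non-zero and defined over $k$, and all the coefficients $t_j$ are non-negative rational numbers.

A form $q=f+\sum t_j\ell_j^2$ is \emph{small} if it is positive definite on some hyperplane and $\{q\leq0\}\subset U\cup-U$. Adding further squares preserves smallness. If a small form takes a negative value, then it defines an $n$-dimensional ellipsoid that is relatively compact in $U$.

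We say that $q$ is \emph{steep at $y$} if $q(v)\geq A\|v\|_y^2$ for all $v\in\ker\varphi_y$, where $A$ is the constant of the next lemma.

\begin{lemma}\label{lem:steep}
There is $A>0$ such that $q=f+\sum t_j\ell_j^2$ is small as soon as it is steep at a point $y\in C_{\eps+s}$ with $q(y)\leq0$.
\end{lemma}

\begin{proof}
By cocompactness, $|f|\leq c\|\cdot\|_y^2$ for a uniform $c$. The function $\sqrt{q-f}$ is a seminorm. So, if $v\in\ker\varphi_y$ and $q(y+v)\leq0$, then
$$\sqrt{A-c}\,\|v\|_y\leq\sqrt c\,\big(\|y\|_y+\|y+v\|_y\big).$$
For large $A$, this forces $y+v$ to be so close to $y$ that it lies over $U$.
\end{proof}

\begin{definition}
A \emph{piecewise quadric} is a function
$$F=q+\sum_j t_j(\ell_j)_+^2$$
on the cone over $U$, where $q$ is either $f$ or a small form, and the sets $\{\ell_j\geq0\}$ form a locally finite family in $\O_0$. Its \emph{walls} are the hyperplanes $\ker\ell_j$, and we write $D_F=\{y\in U\mid F(y)<0\}$.

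We call $F$ \emph{solid} if $q$ is small and the sum is finite. The \emph{flips} of a solid $F$ are the solid piecewise quadrics $q+\sum t_j(\pm\ell_j)_+^2$, one for each choice of the signs.
\end{definition}

Note that a piecewise quadric is $C^{1,1}$.

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

In Sections \ref{sec:F0} and \ref{sec:balance} we build a $\Lambda$-invariant family of piecewise quadrics, and in Section \ref{sec:types} we show that it satisfies the gluing equations. Section \ref{sec:closing} provides the arithmetic pieces, which are assembled into a closed projective manifold in Section \ref{sec:assemble}. Convexity and strict convexity are proved in Sections \ref{sec:convex} and \ref{sec:strict}.

\subsection{A piecewise quadric around the convex core}\label{sec:F0}

\begin{proposition}\label{prop:F0}
There are $\kappa>0$ and a $\Lambda$-invariant family $\Lc_0$ of linear forms, with finitely many orbits, such that $F_0=f+\sum_{\ell\in\Lc_0}\ell_+^2$ is a piecewise quadric and:
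\begin{enumerate}
\item $F_0\leq-\kappa$ on $C_\eps$, and $F_0>0$ on $U\smallsetminus C_{\eps+s}$;
\item for every $y\in U\smallsetminus C_\eps$, the form $f+\sum_{\ell(y)>0}\ell^2$ is steep at $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small, and take a maximal $\delta$-separated $\Lambda$-invariant subset of $S$. For each point $p$ of this net, put
$$\ell_p=d_pW-(\eps-a\delta^2)\,\varphi_p,$$
where $a$ is a large constant. By cocompactness, the constants below can be taken independent of the points and of $\delta$.

Let $y\in U\smallsetminus C_\eps$. Up to scale, $y=p+t\nu$, where $p\in S$, $t>0$, and $\nu$ is the outward normal at $p$. Put $g=W-\eps u_0$, and let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $T_pS$. The forms $d_pg$ and $\mathrm{Hess}_p\,g(e_j,\cdot)$ are a basis of the annihilator of $p$.

Choose points $p_0,p_1,\dots,p_{n-1}$ of the net within $2\delta$ of $p,\,p+b\delta e_1,\dots,p+b\delta e_{n-1}$, where $b$ is a large constant. Then the forms $\ell_{p_0}$ and $(\ell_{p_j}-\ell_{p_0})/(b\delta)$ are close to the above basis. Hence, for some $c>0$,
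\begin{equation}\label{eq:span}
\max_j|\ell_{p_j}(v)|\geq c\,\delta\,\|v\|_y\qquad\text{for all }v\in\ker\varphi_y.
\end{equation}
If $a$ is large compared with $b^2$, then $\ell_{p_j}(p)\geq\delta^2$. The numbers $\ell_{p_j}(\nu)$ are bounded below by a positive constant. So $\ell_{p_j}(y)>0$, and $\ell_{p_j}(y)$ is bounded below by a positive constant when $y\notin C_{\eps+s}$.

On the other hand, the convexity of $W$ gives $\ell_p(y)\leq W(y)-(\eps-a\delta^2)\varphi_p(y)$ for all $y\in\O_0$ and all $p$ in the net. The function $y\mapsto\varphi_p(y)$ is proper on $\O_0$, and has a unique and non-degenerate minimum $1$ at $p$. So the sets $\{\ell_p\geq0\}$ are locally finite. Moreover, for $y\in C_\eps$ we have $\ell_p(y)\leq a\delta^2$, and $\ell_p(y)>0$ only if $p$ is within $O(\delta)$ of $y$. The number of such $p$ is bounded. Thus $\sum_p(\ell_p)_+^2=O(\delta^4)$ on $C_\eps$.

Now multiply every $\ell_p$ by $\theta\delta^{-2}$, where $\theta>0$ is a constant. If $\theta$ is small, then $F_0\leq f/2$ on $C_\eps$. If next $\delta$ is small, then $F_0>0$ on $U\smallsetminus C_{\eps+s}$, and (2) follows from \eqref{eq:span}. The estimates survive a sufficiently small equivariant perturbation of the forms, so we may take them to be defined over $k$.
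\end{proof}

\subsection{Inclusion--exclusion}\label{sec:balance}

The function $F_0$ is not solid. We show that, near its zero set, it is a formal difference of solid piecewise quadrics. Families are always counted with multiplicity.

\begin{proposition}\label{prop:balance}
There are two $\Lambda$-invariant families $\Ac^+$ and $\Ac^-$ of solid piecewise quadrics, each with finitely many orbits, with the following property. Let $g$ be a germ of function at $x\in U$ with $-\kappa/4<g(x)<0$. Then $\{F_0\}\cup\Ac^-$ and $\Ac^+$ have the same number of members whose germ at $x$ is $g$.
\end{proposition}

\begin{proof}
Given such a germ $g$, we write $[F]=1$ if $F$ has germ $g$ at $x$, and $[F]=0$ otherwise.

\smallskip\noindent
\emph{Step 1: cutting into small bodies.}
Let $r>0$ be a small rational number, and let $(p_i)$ be a maximal $r$-separated $\Lambda$-invariant subset of $C_{\eps+s}$. For each $i$, take $\|\cdot\|_{p_i}$-orthonormal coordinates $x_0=\varphi_{p_i},x_1,\dots,x_n$, and perturb them by much less than $r$ to make them defined over $k$. We do this equivariantly. Let $\square_i(t)$ be the box defined by $|x_j|\leq t\,r\,x_0$ for $j=1,\dots,n$. Let $\Lc_i$ consist of the forms
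$$\frac\eta r(\pm x_j-2rx_0)\quad\text{and}\quad\frac\eta r\Big(\pm x_j+\frac{x_l}2-2rx_0\Big)\qquad(j,l\geq1,\ l\neq j),$$
which we call \emph{weak}, and of the forms $\frac Tr(\pm x_j-5rx_0)$. Put $P_i=\sum_{\ell\in\Lc_i}\ell_+^2$.

Each point lies in at most $\mu$ of the boxes $\square_i(6)$, with $\mu$ independent of $r$. We choose positive rational numbers $T$ and $\eta$, independent of $r$, so that:
\begin{itemize}
\item $f+P_i>0$ on $\O_0$ outside the interior of $\square_i(6)$;
\item $P_i<\kappa/(2\mu)$ on $\square_i(5)$.
\end{itemize}
Note that $P_i$ vanishes on $\square_i(4/3)$, and that the interiors of these boxes cover $C_{\eps+s}$.

For a finite set $I$ of indices, put $F_I=F_0+\sum_{i\in I}P_i$. If $[F_I]=1$, then $x\in C_{\eps+s}$ and $x\in\square_i(6)$ for all $i\in I$. Moreover some $P_{i_0}$ vanishes near $x$, and adding or removing $i_0$ does not change the germ. Hence
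\begin{equation}\label{eq:first}
\sum_I(-1)^{|I|}[F_I]=0.
\end{equation}

From now on we only consider the non-empty $I$ with $D_{F_I}\neq\varnothing$. They fall into finitely many orbits. For such an $I$, we delete from $F_I$ the forms of $\Lc_0$ that are negative on $\bigcap_{i\in I}\square_i(6)$. This affects neither $\{F_I\leq0\}$ nor the germs along it. The family $\Lc_I$ of the remaining forms has cardinality bounded independently of $r$.

\smallskip\noindent
\emph{Step 2: making the bodies solid.}
At a point of $\O_0\smallsetminus\square_i(5)$, pick $j\geq1$ with $|x_j|$ maximal. The $n$ weak forms with this index $j$ and with the sign of $x_j$ are positive there. For a weak form $\ell$, put $\bar\ell=(\lambda r/\eta)\ell$. The rational number $\lambda$ is chosen, independently of $r$, so that for every such $n$-tuple the form $f+\sum\bar\ell^{\,2}$ is steep at all points of $\square_i(6)$. We assume that $\lambda r<\eta$. For $\ell\in\Lc_0$, put $\bar\ell=\ell$.

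Let $\Jc_I$ be the collection of the subsets $J\subset\Lc_I$, made of weak forms and forms of $\Lc_0$, for which there is $y\in D_{F_I}$ such that
\begin{equation}\label{eq:J}
\ell(y)>0\ \text{ for all }\ell\in J,\qquad\text{and}\qquad q_J=f+\sum_{\ell\in J}\bar\ell^{\,2}\ \text{ is steep at }y.
\end{equation}
Since $q_J(y)\leq F_I(y)<0$, the form $q_J$ is small by Lemma \ref{lem:steep}.

Every $y$ with $-\kappa/2<F_I(y)<0$ satisfies \eqref{eq:J} for some $J$. If $y\notin C_\eps$, this is Proposition \ref{prop:F0}.(2). If $y\in C_\eps$, then $P_i(y)>\kappa/(2\mu)$ for some $i\in I$. Thus $y\in\square_i(6)\smallsetminus\square_i(5)$, and we take for $J$ an $n$-tuple of weak forms as above.

For a subcollection $\Kc\subset\Jc_I$, define
$$F_{I,\Kc}=F_I+\sum_{\ell\in\bigcup\Kc}(-\bar\ell)_+^2.$$
If $\Kc$ has a member $J$, then $F_{I,\Kc}$ is solid, with quadratic part $q_J$. Indeed, $\ell_+^2+(-c\ell)_+^2=c^2\ell^2+(1-c^2)\ell_+^2$ for $0<c\leq1$. We choose these presentations equivariantly.

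Each $\bar\ell$ in the sum has norm bounded independently of $r$, and is positive somewhere on $D_{F_I}$, which has diameter $O(r)$. Hence $0\leq F_{I,\Kc}-F_I=O(r^2)$ on $D_{F_I}$. We fix $r$ so that this difference is less than $\kappa/4$.

If $[F_{I,\Kc}]=1$ for some $\Kc$, then $-\kappa/2<F_I(x)<0$. So some $J\in\Jc_I$ consists of forms that are positive at $x$, and adding or removing $J$ does not change the germ at $x$. Therefore $\sum_{\Kc\subset\Jc_I}(-1)^{|\Kc|}[F_{I,\Kc}]=0$. Together with \eqref{eq:first}, this gives
$$[F_0]=\sum_{I\neq\varnothing,\ \Kc\neq\varnothing}(-1)^{|I|+|\Kc|}\,[F_{I,\Kc}].$$
We let $\Ac^+$ and $\Ac^-$ consist of the terms with positive and negative sign.
\end{proof}

Let $\Ac'$ be the family of all the flips of all the members of $\Ac^+$. It contains $\Ac^+$, as the trivial flips. We set
$$\Ac=\{F_0\}\cup\Ac^-\cup(\Ac'\smallsetminus\Ac^+).$$
Each germ as in Proposition \ref{prop:balance} occurs equally often in $\Ac$ and in $\Ac'$.

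\subsection{The gluing equations}\label{sec:types}

Let $F=q+\sum t_j(\ell_j)_+^2$ belong to $\Ac\cup\Ac'$. A point $x\in D_F$ is \emph{regular} unless $F=F_0$ and $x\in C_\eps$. At a regular point, the germ of $F$ determines the solid piecewise quadric
$$F_x=q+\sum_{\ell_j(x)>0}t_j\ell_j^2+\sum_{\ell_j(x)=0}t_j(\ell_j)_+^2.$$
On each chamber cut out by the walls through $x$, the function $F_x$ is a small form. We call the corresponding $n$-dimensional ellipsoids the \emph{ellipsoids of $F_x$}.

We define a family $\Ec=\Ec_n\cup\dots\cup\Ec_0$ of ellipsoids, graded by dimension:
\begin{itemize}
\item $\Ec_n$ consists of the ellipsoids of all the $F_x$, with $x$ regular.
\item $\Ec_{n-1}$ consists of the non-empty intersections of an $E\in\Ec_n$ with a wall of an $F\in\Ac\cup\Ac'$ that agrees with $q_E$ on a non-empty open subset of $E$.
\item For $d\leq n-2$, the set $\Ec_d$ consists of the non-empty intersections of two distinct members of $\Ec_{d+1}$ that are sections of the same member of $\Ec_{d+2}$.
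\end{itemize}
These ellipsoids are relatively compact in $U$. Since $\Lambda$ acts properly, $\Ec$ is locally finite and consists of finitely many free $\Lambda$-orbits.

We write $\tau\leq E$ if one can go from $E$ to $\tau$ within $\Ec$ by repeatedly taking a section of codimension one. By residual finiteness, we may replace $\Lambda$ with a finite-index subgroup so that
\begin{equation}\label{eq:distinct}
\text{for each }E\in\Ec,\text{ the ellipsoids }\tau\leq E\text{ lie in distinct }\Lambda\text{-orbits.}
\end{equation}

\begin{lemma}\label{lem:meet}
If $\tau,\tau'\leq E$ intersect, then $\tau\cap\tau'\in\Ec$, and $\tau\cap\tau'\leq\tau,\tau'$.
\end{lemma}

\begin{proof}
We argue by induction on $\dim E$, and may assume $\tau,\tau'\neq E$. Suppose first that $\tau'$ has codimension one. Choose $E_1<E$ of codimension one with $\tau\leq E_1$. If $E_1=\tau'$, we are done. Otherwise $E_1\cap\tau'$ belongs to $\Ec$ and has codimension one in both, and we apply the inductive hypothesis to $\tau$ and $E_1\cap\tau'$ in $E_1$.

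In general, choose $E_2<E$ of codimension one with $\tau'\leq E_2$. We apply the first case to $\tau$ and $E_2$, and then the inductive hypothesis in $E_2$.
\end{proof}

A \emph{cell} of $E$ is a component of $E\smallsetminus\bigcup_{\tau<E}\tau$. Cells are convex, and they are \emph{bounded} or \emph{unbounded} for the hyperbolic metric.

Let $x\in D_F$ be regular. By Lemma \ref{lem:meet}, below each ellipsoid of $F_x$ there is a smallest member $E$ of $\Ec$ that contains $x$. It is the same for all the ellipsoids of $F_x$, since those of two adjacent chambers share a section through $x$ that belongs to $\Ec_{n-1}$. We then say that $G=F_x$ is a \emph{type along $E$}. Let $\Gc_E$ be the finite set of the types along $E$.

The walls of a type $G\in\Gc_E$ contain $E$. So all the quadratic forms of $G$ give the same orthogonal complement to $V_E$. It follows that:
\begin{itemize}
\item[$(**)$] every isometry of $E$ extends to one element of $\mathrm{SL}^\pm(V)$ that preserves $G$ and induces the standard extension on each ellipsoid of $G$.
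\end{itemize}

Suppose that some $F\in\Ac\cup\Ac'$ has the germ of $G\in\Gc_E$ at a point of a cell $c$ of $E$. By the definition of $\Ec_{n-1}$ and Lemma \ref{lem:meet}, each wall of $F$ either contains $E$ or misses all the cells of $E$. So $F$ has the germ of $G$ at every point of $c$. We say that $F$ \emph{has type $G$ on $c$}.

\begin{proposition}\label{prop:equations}
For each $E\in\Ec$ and $G\in\Gc_E$ there is an integer $w(E,G)\geq0$ such that:
\begin{enumerate}
\item on each cell of $E$, exactly $w(E,G)$ members of $\Ac'$ have type $G$;
\item on each unbounded cell of $E$, exactly $w(E,G)$ members of $\Ac$ have type $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c,c'$ be cells of $E$, and suppose that some flip of $F\in\Ac^+$ has type $G$ on $c$. Each linear form of $F$ either vanishes on $E$ or has constant non-zero signs on $c$ and on $c'$. Changing the sign of the forms for which these two signs differ turns the flips of type $G$ on $c$ into the flips of type $G$ on $c'$. This proves (1).

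An unbounded cell contains points at which $q_E>-\kappa/4$, so (2) follows from (1) and Proposition \ref{prop:balance}.
\end{proof}

Let $F\in\Ac$. A point $x\in D_F$ is \emph{outer} if it lies in an unbounded cell of some $E\in\Ec$ on which $F$ has some type $G\in\Gc_E$. In this case $E$ and $G$ are determined by the germ of $F$ at $x$. The other points of $D_F$ are \emph{inner}.

If a cell of $E$ has in its closure one point of a cell of $\tau\leq E$, then it has that whole cell in its closure. So the outer points form an open set. An inner point lies either in $C_\eps$ or in a bounded cell. If it is in the closure of an outer cell of $E$, then it lies in a bounded cell of some $\tau<E$.

For each $E\in\Ec$ we now choose a closed hyperbolic ball $K_E\subset E$, equivariantly and by decreasing dimension, such that:
\begin{itemize}
\item for all $\tau\leq E$, the interior of $K_E$ meets every cell of $\tau$ and contains the closures of the bounded ones;
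\item $K_E$ contains $\{q_E\leq-\kappa/8\}\cap E$, and contains $K_{E'}\cap E$ for all $E'\geq E$.
\end{itemize}
The \emph{trunk} of $F\in\Ac$ consists of its inner points, and of its outer points that lie in the ball $K_E$ of their ellipsoid $E$. It is a closed neighbourhood of the set of inner points in $D_F$. The disjoint union of the trunks is compact modulo $\Lambda$, and the trunk of $F_0$ contains $\{F_0\leq-\kappa/8\}\supset C_\eps$.

\subsection{Closing up the ellipsoids}\label{sec:closing}

We next turn the ellipsoids into closed hyperbolic manifolds that fit together. By decreasing dimension, choose equivariantly an arithmetic group $\G_E$ as in Fact \ref{fact:BHW} for each $E\in\Ec$, with $\G_\tau<\G_E$ whenever $\tau\leq E$. We write
$$\Pc(E)=\{\tau\mid\tau<E\}\cup\{K_E\}\qquad\text{and}\qquad Z_E=K_E\cup\bigcup_{\tau<E}\tau.$$
The following is a combination theorem in the spirit of Baker and Cooper \cite{BC}.

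\begin{proposition}\label{prop:closing}
For every $R>0$ there is an equivariant family of finite-index subgroups $N_E<\G_E$, with $N_\tau<N_E$ for $\tau\leq E$, that satisfies the following. Here $Q_E$ denotes the group generated by the $N_\tau$ with $\tau<E$, and $N_{K_E}$ is the trivial group.
\begin{enumerate}
\item\label{it:sparse} For each $x\in E$ there is $g\in N_E$ such that, if $h\in N_E$ and $\tau\in\Pc(E)$ satisfy $d(x,h\tau)\leq R$, then $h\in gN_\tau$.
\item\label{it:retract} The group $Q_E$ is the colimit of the groups $N_\tau$, $\tau<E$. It is quasiconvex, and is a retract of $N_E$.
\item\label{it:simply} The components of $N_EZ_E$ are the translates of $Q_EZ_E$. The latter is simply connected and has stabiliser $Q_E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the statement for the ellipsoids of dimension at most $d$ and for all $R$, by induction on $d$. The case $d=0$ is trivial. Let $\dim E=d$. We take constants $R\ll\rho\ll R'$, and assume that the groups $N_\tau$ of lower dimension have been constructed for $R'$.

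The set $Z_E$ is a finite union of convex sets whose nerve is a cone, so it is simply connected. Its path metric exceeds the hyperbolic distance by at most a constant $c$. Indeed, all the members of $\Pc(E)$ meet $K_E$, so a geodesic from $\tau$ to $\tau'$ has a point at bounded distance from both. By $(*)$, that point is at bounded distance from $\tau\cap\tau'$ or from $K_E$.

Let $\hat Q$ be the colimit of the $N_\tau$. Let $\hat Z$ be the quotient of $\hat Q\times Z_E$ by the relations $(gh,x)\sim(g,hx)$, for $\tau<E$, $x\in\tau$ and $h\in N_\tau$. It is a connected union of \emph{pieces}, one copy of $\tau\in\Pc(E)$ for each coset $gN_\tau$, and we give it the path metric. There is a natural map $\pi\colon\hat Z\to E$.

Call $x\in Z_E$ \emph{central} if, whenever $\tau<E$, $\tau'\in\Pc(\tau)$, $h\in N_\tau$ and $d(x,h\tau')\leq\rho$, we have $h\in N_{\tau'}$. Let $x$ be central, and let $y\in Z_E$ be within distance $\rho$ of $x$. Suppose that $y\in\tau$, $h\in N_\tau$, and $h^{-1}y$ lies in some $\tau''\in\Pc(E)$. Using Lemma \ref{lem:meet} and $K_E\cap\tau\subset K_\tau$, centrality gives $h\in N_{\tau''}$ and $y\in\tau''$. Thus the only pieces through $(1,y)$ are pieces of $1\times Z_E$. So the $\rho$-ball about $(1,x)$ meets no other piece.

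\smallskip\noindent
\emph{Claim: each point of $\hat Z$ has a representative $(g,x)$ with $x$ central.}
Give $K_E$ dimension $-1$. By $(*)$, there are radii $\rho_{-1}\geq\rho_0\geq\dots\geq\rho_{d-1}=\rho$ with the following property. If $\alpha,\tau<E$ and $\alpha\not\leq\tau$, then a point within $\rho_{\dim\alpha}$ of both is within $\rho_{\dim\alpha-1}$ of $\alpha\cap\tau$ or of $K_E$. We may also assume that the $\rho$-neighbourhood of each $K_\tau$ is within $\rho_{-1}$ of $K_E$. We take $R'$ much larger than $\rho_{-1}$ and than the diameters of the balls.

Among all representatives $(g,x)$ of the given point and all $\alpha\in\Pc(E)$ with $d(x,\alpha)\leq\rho_{\dim\alpha}$, choose one with $\dim\alpha$ minimal. Let $\tau,\tau',h$ be as in the definition of centrality, and let $y\in h\tau'$ be within $\rho$ of $x$.

If $\alpha=K_E$, then $d(y,K_\tau)\leq R'$, and \eqref{it:sparse} for $\tau$ gives $h\in N_{\tau'}$.

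Otherwise, by minimality, $\alpha$ is below every ellipsoid of $\Pc(E)$ that is within $\rho$ of $x$. This applies to $\tau$ and to an ellipsoid containing $x$. By \eqref{it:sparse} for $\tau$ at $y$, there is $g'\in N_\alpha$ with $h\in g'N_{\tau'}$. Then $(gg',g'^{-1}x)$ is another representative, and $g'^{-1}x$ is within $\rho_{\dim\alpha}$ of $\alpha$ and within $\rho$ of $\tau'$. Minimality forces $\tau'\neq K_\tau$ and $\alpha\leq\tau'$. So $h\in N_{\tau'}$, and the claim is proved.

\smallskip
Let $\tilde Z$ be the universal cover of $\hat Z$. By the claim, and since $Z_E$ is simply connected, the geodesics of $\tilde Z$ map to $\rho$-local $(1,c)$-quasigeodesics in $E$. For large $\rho$, these are global quasigeodesics, with constants independent of $\rho$. Hence, if $\rho$ is large enough, two points of $\tilde Z$ whose images are within $2R$ are at distance less than $\rho$. They then lie in one copy of $Z_E$.

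It follows that $\tilde Z\to E$ is injective. So $\hat Z$ is simply connected, and $\pi$ is an injective quasi-isometric embedding. By the claim, distinct copies of $K_E$ in $\hat Z$ are disjoint, so $\hat Q\to Q_E$ is an isomorphism. The group $Q_E$ acts cocompactly on $\hat Z$, and is therefore quasiconvex. The claim also gives \eqref{it:sparse} with $Q_E$ in place of $N_E$.

Only finitely many double cosets $Q_EhQ_E\neq Q_E$ of $\G_E$ bring $Q_EZ_E$ within $2R$ of itself. By Fact \ref{fact:BHW}, some finite-index subgroup $N_E<\G_E$ contains $Q_E$, retracts onto it, and avoids these double cosets. It satisfies all the requirements. We make this choice once in each $\Lambda$-orbit.
\end{proof}

We fix such groups, with $R$ larger than the diameters of all the balls $K_E$, and put $M_E=E/N_E$. By \eqref{it:sparse}, the ball $K_E$ and the manifolds $M_\tau$, $\tau\leq E$, embed in $M_E$.

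\begin{lemma}\label{lem:extend}
Let $E_0\in\Ec$. Every homomorphism from $N_{E_0}$ to a group $\Phi$ belongs to a $\Lambda$-invariant family of homomorphisms $\phi_E\colon N_E\to\Phi$, $E\in\Ec$, with $\phi_E|_{N_\tau}=\phi_\tau$ for $\tau\leq E$.
\end{lemma}

\begin{proof}
Define $\phi_\tau$ by restriction for $\tau\leq E_0$, and by invariance on the translates of these ellipsoids. This is consistent by \eqref{eq:distinct}. Treat the other orbits by increasing dimension. The $\phi_\tau$ with $\tau<E$ define a homomorphism on the colimit $Q_E$, which we compose with the retraction $N_E\to Q_E$.
\end{proof}

Let $E^\circ$ be the complement in $E$ of the $N_E$-translates of all the $\tau<E$. It is the complement of a locally finite family of hyperplanes, so its components are convex. The bounded cells of $E$ are among them.

A \emph{block} of $E$ is the quotient $Y$ of a polyhedron $\tilde Y$ by its stabiliser in $N_E$, where $\tilde Y$ is the closure of a component of $E^\circ$ that is not a translate of a bounded cell. We take one block for each $N_E$-orbit of such components. There are finitely many blocks, they are compact, and their interiors embed disjointly in $M_E$. We denote by $\Sigma_Y\subset Y$ the union of $\partial Y$ and of the preimage of $K_E\subset M_E$.

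\begin{lemma}\label{lem:injective}
The fundamental group of each component of $\Sigma_Y$ injects in $N_E$, with quasiconvex image.
\end{lemma}

\begin{proof}
The preimage of $\Sigma_Y$ in $\tilde Y$ is $\tilde Y\cap N_EZ_E$. Let $Z$ be a component of $N_EZ_E$ that meets $\tilde Y$. The nearest-point projection onto $\tilde Y$ fixes $\tilde Y$ and sends its complement into $\partial\tilde Y\subset N_EZ_E$. So it maps $Z$ to a connected subset of $N_EZ_E$ that meets $Z$. Therefore it retracts $Z$ onto $Z\cap\tilde Y$.

By Proposition \ref{prop:closing}.\eqref{it:simply}, the set $Z\cap\tilde Y$ is thus connected and simply connected. Its stabiliser in $\pi_1Y$ is the intersection of the stabilisers of $Z$ and of $\tilde Y$, which are both quasiconvex.
\end{proof}

\subsection{Assembling the manifold}\label{sec:assemble}

Our manifold will be made of copies of the trunks and of finite covers of the blocks.

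A \emph{label} is a triple $(E,G,p)$, where $G\in\Gc_E$ and $p\in M_E$ is interior to a block. Lift $p$ to $x\in E^\circ$. By Proposition \ref{prop:closing}.\eqref{it:sparse}, in an ellipsoid $E'$ of $G$, the only $N_{E'}$-translates of ellipsoids $\tau\leq E'$ that pass through $x$ are the $\tau$ with $E\leq\tau\leq E'$. So each point of $\{G<0\}$ close to $x$ has an ellipsoid, a type, and a position in a block. In other words, it has a label.

We call this small labelled neighbourhood of $x$ the \emph{model} of $(E,G,p)$. Its points have distinct labels. By $(**)$, changing the lift $x$ changes the model by an element of $\mathrm{SL}^\pm(V)$ that preserves $G$ and the labels.

The outer points of the trunks have labels too. We label an inner point $x\in D_F$ by the pair $(F,x)$, and its model is a small neighbourhood in the trunk. The \emph{$d$-skeleton} of a labelled space consists of the inner points and of the points with $\dim E\leq d$.

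\begin{definition}\label{def:assembly}
A \emph{$d$-assembly of multiplicity $m\geq1$} is a locally compact Hausdorff space $X^d$, with a proper cocompact action of $\Lambda$ and an equivariant labelling, such that:
\begin{enumerate}
\item each point has a neighbourhood homeomorphic, by a label-preserving map, to the $d$-skeleton of its model;
\item each label $(E,G,p)$ with $\dim E\leq d$ is carried by exactly $m\,w(E,G)$ points;
\item the inner points and the points with $p\in K_E$ form, equivariantly, $m$ copies of the $d$-skeleton of the disjoint union of the trunks.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:assembly}
There exists an $n$-assembly.
\end{proposition}

\begin{proof}
Ellipsoids of dimension $0$ have no blocks, so the inner points of the trunks form a $0$-assembly. Suppose that $X^{d-1}$ is a $(d-1)$-assembly of multiplicity $m$.

\smallskip\noindent
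\emph{Step 1: the covers to be filled.}
Let $E\in\Ec_d$, let $G\in\Gc_E$, and let $Y$ be a block of $E$. Consider the set of pairs $(b,z)\in\partial Y\times X^{d-1}$ for which the model of $z$ contains points with labels $(E,G,p)$ that tend to $z$ while $p$ tends to $b$ in $Y$.

For such a pair, the model of $z$ contains a closed $d$-dimensional sector of type $G$, which is identified with a neighbourhood of $b$ in $Y$. The boundary of this sector lies in $X^{d-1}$. It provides a local section of the projection $(b,z)\mapsto b$.

We claim that each fibre has $m\,w(E,G)$ elements. The point $b$ lies over a point $p\in M_\tau$ coming from $\tau^\circ$, for a unique $\tau<E$. If $p$ lies in a bounded cell of $\tau$, the claim follows from Definition \ref{def:assembly}.(3) and Proposition \ref{prop:equations}.(2).

Otherwise, $b$ determines one of the sectors $c$ into which $E$ is cut by the ellipsoids $E'$ with $\tau\leq E'<E$. The fibre has $m\sum w(\tau,G')$ elements, where the sum runs over the $G'\in\Gc_\tau$ that have the germ of $G$ along $c$. Pick a point $x$ in a cell of $\tau$, and count the members of $\Ac'$ that have type $G$ on $c$ near $x$, according to their type at $x$. By Proposition \ref{prop:equations}.(1), we get $\sum w(\tau,G')=w(E,G)$, as claimed.

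We thus have a covering of $\partial Y$ of degree $m\,w(E,G)$. The rest of $\Sigma_Y$ is made of sets $\bar c\cap K_E$, with $c$ an unbounded cell of $E$. Over such a set we take one sheet for each copy of the trunk of an $F\in\Ac$ that has type $G$ on $c$. Since $K_E\cap\tau\subset K_\tau$, Definition \ref{def:assembly}.(3) shows that these sheets agree with our covering over $\partial Y$. We obtain a covering
$$\Sigma_{Y,G}\longrightarrow\Sigma_Y$$
of degree $m\,w(E,G)$.

\smallskip\noindent
\emph{Step 2: passing to a finite cover.}
This covering need not extend over $Y$. However, on each component of $\Sigma_Y$, the kernel of its monodromy is a quasiconvex subgroup of $N_E$ by Lemma \ref{lem:injective}, hence a separable one. So $N_E$ has a finite quotient whose kernel meets the fundamental group of that component inside the kernel of the monodromy.

Apply Lemma \ref{lem:extend} to these quotients. Then take the product over all the components and over the finitely many orbits of pairs $(Y,G)$ of dimension $d$. We get a compatible invariant family of homomorphisms $\phi_E\colon N_E\to\Phi$, $E\in\Ec$, to a finite group.

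Let $\Pi_E=(E\times\Phi)/N_E$ be the associated principal $\Phi$-bundle over $M_E$. It restricts to $\Pi_\tau$ over $M_\tau$, and is canonically trivial over $K_E$. These bundles pull back to a covering $\hat X^{d-1}\to X^{d-1}$, trivial over the trunks, on which $\Lambda$ acts through its action on the ellipsoids and trivially on $\Phi$. The space $\hat X^{d-1}$ is a $(d-1)$-assembly of multiplicity $m|\Phi|$.

The covering that Step 1 associates to $\hat X^{d-1}$ is the fibre product of $\Sigma_{Y,G}$ and $\Pi_E|_{\Sigma_Y}$. By the choice of $\phi_E$, it is isomorphic to $m\,w(E,G)$ copies of $\Pi_E|_{\Sigma_Y}$. So it extends to a covering of $Y$, namely $m\,w(E,G)$ copies of $\Pi_E|_Y$.

\smallskip\noindent
\emph{Step 3: filling.}
Attach these coverings of the blocks to $\hat X^{d-1}$ along their boundaries, equivariantly, by the maps $(b,z)\mapsto z$. At each point $z$, every $d$-dimensional sector of the model is added exactly once. The resulting space therefore satisfies Definition \ref{def:assembly}.(1). It satisfies (2) and (3) by construction.
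\end{proof}

In an $n$-assembly $X^n$, the models are open subsets of $\Sb^n$. By $(**)$, the transition maps are locally given by elements of $\mathrm{SL}^\pm(V)$ that respect the piecewise quadrics. So $X^n/\Lambda$ is a closed projective manifold, which carries a negative $C^{1,1}$ homogeneous function $F$ of degree two.

We denote by $X_R$ a component of $X^n/\Lambda$ that contains a copy of $C_\eps/\Lambda$. The index records the parameter of Proposition \ref{prop:closing}. The piecewise quadrics, ellipsoids, types and trunks do not depend on $R$.

\subsection{Convexity}\label{sec:convex}

\begin{proposition}\label{prop:convex}
The manifold $X_R$ is convex projective.
\end{proposition}

\begin{proof}
Outside the copies of $C_\eps$, the quadratic pieces of $F$ have signature $(n,1)$. Since $F$ is $C^{1,1}$, the function $\sqrt{-F}$ is strongly concave there.

Choose a smooth, concave, non-decreasing function $\chi$ on $(0,\infty)$ with $\chi(t)=t$ for $t\leq\frac12\sqrt\kappa$ and with $\chi$ constant for $t\geq\frac34\sqrt\kappa$. On the copies of $\{F_0<-\kappa/8\}$, put $u=u_0\,\chi(t)$, where $t=\sqrt{-F}/u_0$. Elsewhere put $u=\sqrt{-F}$. The two formulas agree near the frontier. On the first set, $u$ is a multiple of $u_0$ near $C_\eps$, and
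$$\mathrm{Hess}\,u\ \leq\ \chi'(t)\,\mathrm{Hess}\sqrt{-F}+\big(\chi(t)-t\chi'(t)\big)\,\mathrm{Hess}\,u_0$$
almost everywhere. The two coefficients are non-negative and never both zero. So $u$ is positive and strongly concave, and Fact \ref{fact:koszul} applies.
\end{proof}

We write $X_R=\O_R/\G_R$, and also denote by $u$ the lifted concave function on the cone over $\O_R$.

\subsection{Strict convexity}\label{sec:strict}

\begin{proposition}\label{prop:strict}
If $R$ is large enough, then $\O_R$ is strictly convex.
\end{proposition}

\begin{proof}
Suppose that this fails along a sequence $R\to\infty$. By Fact \ref{fact:benoist}, each $\O_R$ has a triangular plane section. Let $z_R\in X_R$ be the image of a point of this triangle. We pass to subsequences without further mention.

\smallskip\noindent
\emph{Step 1: the geometry around $z_R$.}
Measure the length of paths outside the trunks with the hyperbolic metrics of the blocks. We distinguish two cases.

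Suppose first that $z_R$ stays at bounded distance from the trunks. Using $\Lambda$, we may assume that it stays at bounded distance from a fixed compact part of a copy of the trunk of a fixed $F_*\in\Ac$. By Proposition \ref{prop:closing}.\eqref{it:sparse}, the $R$-neighbourhood of each $K_E$ is cut only by the ellipsoids $\tau<E$ themselves, and not by their other translates.

Otherwise, let $d$ be minimal such that $z_R$ stays at bounded distance from the $d$-skeleton. Then $z_R$ is at bounded distance from a point with label $(E,G,p_R)$, where $E\in\Ec_d$ and $G$ are fixed. Put $F_*=G$, and lift $p_R$ to $x_R\in E$. Paths lift to the covers of the blocks, so minimality implies that $d(x_R,N_EZ_E)\to\infty$.

Fix $\rho>0$ and an ellipsoid $E'$ of $G$. By Proposition \ref{prop:closing}.\eqref{it:sparse} and $(*)$, for large $R$ the $\rho$-ball about $x_R$ in $E'$ is cut only by the $\tau$ with $E\leq\tau<E'$, and meets no translate of $K_{E'}$. Using $(**)$, we move $x_R$ to a fixed point of $E$.

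In both cases, let $D$ be the component of $D_{F_*}$ that contains the base point. We have a label-preserving map to $X_R$, defined on the trunk or near the base point. We claim that it extends over any given compact subset of $D$ when $R$ is large.

Indeed, each closed cell (in the first case) or sector (in the second) meets the neighbourhoods just described in a convex set, and this set maps to a block. So the map extends uniquely over it, by lifting to the cover of that block. The extensions agree on common faces by uniqueness of lifts.

The extended map is projective and respects $u$. After normalising the developing maps, we conclude that:
\begin{itemize}
\item every compact subset of $D$ lies in $\O_R$ for large $R$;
\item on such a subset, $u$ equals a positive function $u_*$ on $D$ that does not depend on $R$ and tends to $0$ at the zeros of $F_*$;
\item some triangular plane section of $\O_R$ meets a fixed compact subset of $D$.
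\end{itemize}

\smallskip\noindent
\emph{Step 2: the limit domain.}
The convex sets $\overline{\O_R}\subset\Sb^n$ subconverge in the Hausdorff topology. Let $\O_\infty\supset D$ be the interior of the limit. By Lemma \ref{lem:limitset}, the frontier of $D$ is contained in $\{F_*=0\}\cup L$.

No frontier point $y$ of $D$ with $F_*(y)=0$ lies in $\O_\infty$. Otherwise a fixed affine ball about $y$ would lie in $\O_R$ for large $R$. On the ball of half the radius, any two values of a positive concave function have ratio at most $3$. This contradicts the behaviour of $u_*$ near $y$.

As $L$ has codimension at least two, $\O_\infty\smallsetminus L$ is connected, so it equals $D$. Hence $\O_\infty$ is properly convex and $\partial\O_\infty\subset\{F_*=0\}\cup L$.

The set $L$ contains no segment. Near its zeros in $U$, the function $F_*$ is made of finitely many small forms, none of which vanishes on a segment. So $\O_\infty$ is strictly convex. But the triangles subconverge to a triangular plane section of $\O_\infty$, since they meet a fixed compact subset of it. This is a contradiction.
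\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $X=X_R=\O/\G$ with $R$ large. Item \eqref{it:strict} follows from Propositions \ref{prop:convex} and \ref{prop:strict} and Fact \ref{fact:benoist}.

The manifold $X$ contains $C_\eps/\Lambda$ with its projective structure. So, up to conjugation, $\Lambda<\G$ and $C_\eps\subset\O$. The group $\Lambda$ acts cocompactly on the convex set $C_\eps$, and straight segments are geodesics for the Hilbert metric of $\O$. Hence $\Lambda$ is quasiconvex in $\G$, which gives item \eqref{it:sub}.

A cocompact lattice of $H$ embeds in no Coxeter group and in no right-angled Artin group. For $\mathrm{SU}(2,1)$ this is a theorem of Py \cite{Py}. For $\mathrm{Sp}(2,1)$ it holds because the lattice is an infinite Kazhdan group, so it embeds in no group with the Haagerup property. This also gives item \eqref{it:T}.

Finally, by Agol \cite{Ag} and Haglund and Wise \cite{HW}, a cubulated hyperbolic group has a finite-index subgroup that embeds in a right-angled Artin group. This proves item \eqref{it:cub}.
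\end{proof}

\end{document}
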